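\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vfi}{\varphi}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}[theorem]{Definition}

\title[Jakobson's theorem with arbitrary noise]{Jakobson's theorem for
quadratic maps with noise of arbitrary law}
\author{Claude}
\date{Autonomous unpublished manuscript}
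\subjclass[2020]{Primary: 37H15. Secondary: 37D25, 37E05}

\begin{document}

\begin{abstract}
We prove that the abundance of chaos in the quadratic family survives
small independent noise of any law. Outside a set of parameters whose
measure tends to zero with the amplitude of the noise, uniformly in its
law, the random map either has negative Lyapunov exponent, or has a
positive exponent and a unique absolutely continuous stationary measure,
both close to those of the unperturbed map. The noise may be atomic: the
second alternative holds for the random iteration of a positive measure
set of pairs of logistic maps. The results extend, with finitely many
invariant measures, to stationary forcings with a polynomial bound on
their memory, including Markov chains and quasi-periodic square waves. We
show by an example that some bound on the memory is necessary.
\end{abstract}

\maketitle

\section{Introduction}

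The subject of this paper is the abundance of positive Lyapunov exponents,
and of absolutely continuous invariant measures, for random compositions
of quadratic maps. Araujo and Solano \cite{AS} extended a theorem of
Keller \cite{Ke} by showing that the first property implies the second
over an essentially arbitrary ergodic base. This leaves the question of
when the exponent is positive, which they raise for the quadratic family
with uniformly distributed noise in \cite[Section 2.1]{AS}. We establish
both properties for small noise of \emph{every} law, at most of the
parameters where they hold without noise.

The simplest new case is a coin toss between two maps. Let
$g_t(x)=tx(1-x)$ on $[0,1]$.

\begin{corollary}\label{cor:two}
Let $0<p<1$. There is a set of pairs $(s,t)\in(3,4)^2$ of positive planar
Lebesgue measure for which the following holds. The random iteration of
$g_s$ and $g_t$, chosen independently with probabilities $p$ and $1-p$,
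has a unique absolutely continuous stationary probability measure. Almost
every random orbit of Lebesgue almost every point equidistributes to this
measure, and its Lyapunov exponent is a positive constant.

For almost every $a\in(3,4)$ such that $g_a$ has no attracting cycle,
$(a,a)$ is a density point of this set.
\end{corollary}

Without noise, Jakobson \cite{Ja} proved that a positive measure set of
quadratic maps have an absolutely continuous invariant probability. Other
proofs and extensions are due to Benedicks and Carleson \cite{BC}, Tsujii
\cite{Ts}, and Gao and Shen \cite{GS}. Lyubich \cite{Ly} showed that
almost every quadratic map either has such a measure or has an attracting
cycle. Avila and Moreira \cite{AM} showed that almost every map of the
first kind is Collet--Eckmann.

For independent noise \emph{with a density}, stochastic stability of such
maps was proved by Katok and Kifer \cite{KK}, Benedicks and Young
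\cite{BY}, Baladi and Viana \cite{BV} and Shen \cite{Sh}; see also
\cite{BBM}, and \cite{BlY} for circle maps. The closest of these works to
ours is \cite{Sh}. It allows a much larger class of unperturbed maps than
we do, and its expanding inducing scheme covers the uniform noise of
\cite{AS}. It assumes that noise of amplitude $\ep$ gives every Borel set
$E$ probability at most $L(\Leb(E)/2\ep)^{1/L}$. Under such a hypothesis
the noise itself keeps orbits from coming too close to the critical point,
and every stationary measure is automatically absolutely continuous.

Both features are lost when the noise has atoms. Indeed, Goverse and
Kleptsyn \cite{GK} found finite families of smooth non-invertible circle
maps, with no common invariant measure, whose physical stationary measure
is purely atomic. The random iteration of two logistic maps was studied by
Bhattacharya and Rao \cite{BR}, in ranges where the maps are monotone on a
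common invariant interval. Absolutely continuous stationary measures are
known for special systems such as $\{g_2,g_4\}$, where the critical point
is either fixed or sent to a common repelling fixed point \cite{AGH,HK}.
To our knowledge, there was no analogue of Jakobson's theorem for atomic
noise.

\subsection{Statement of the results}

\subsubsection{The setting}
We consider a family
\[
f_t(x)=A(t)-B(t)x^2,\qquad t\in\J,
\]
where $\J$ is a bounded open interval, and we assume:
\begin{enumerate}
\item[$(H_1)$] $A$ and $B$ are $C^1$, $B>0$, and the product $AB$ takes
values in $(-1/4,2)$ and has nowhere vanishing derivative.
\end{enumerate}
The map $f_t$ is linearly conjugate to $y\mapsto A(t)B(t)-y^2$. The main
examples are $t-x^2$ and, after a translation, $g_t$ for $1<t<4$. We fix
symmetric compact intervals $I_a$, varying continuously with $a$, such
that $f_a(I_a)\subset\operatorname{int}I_a$.

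A \emph{forcing} consists of an ergodic measure preserving map $\alpha$ of
a Polish probability space $(\X,\nu)$ and a measurable function
$\omega:\X\to\R$. Its \emph{amplitude} is $\sup|\omega|$, and we write
$\omega_n=\omega\circ\alpha^n$. For small amplitude it defines
skew-products
\[
\vfi_a:\X\times I_a\to\X\times I_a,\qquad
\vfi_a(\theta,x)=\big(\alpha(\theta),f_{a+\omega(\theta)}(x)\big).
\]
We write $\vfi_a^n(\theta,x)=(\alpha^n(\theta),f^n_{a,\theta}(x))$. Our
only assumption on the law of $(\omega_n)$ is a bound on its memory, with
constants $K\ge1$ and $d\ge0$.
\begin{enumerate}
\item[$(H_2)$] If $l,n\ge1$, the event $E$ is determined by
$\omega_0,\dots,\omega_{l-1}$, and the event $F$ is determined by
$\omega_l,\dots,\omega_{l+n-1}$, then
$\nu(E\cap F)\le Kn^d\,\nu(E)\,\nu(F)$.
\end{enumerate}
By \emph{independent noise} we mean the one-sided shift with a product
measure $\nu=\nu_0^{\N}$, where $\omega$ is the first coordinate. It
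satisfies $(H_2)$ with $K=1$ and $d=0$, whatever the law $\nu_0$.

For a $\vfi_a$-invariant probability $\mu$, let $\bar\mu$ be its
projection to $I_a$ and let
$\lambda(\mu)=\int\log|Df_{a+\omega(\theta)}(x)|\,d\mu$. Its \emph{basin}
is the set of points whose empirical measures converge weakly to $\mu$. We
write $\|\cdot\|$ for the total variation norm, which is the $L^1$ norm on
densities.

\begin{definition}
The map $\vfi_a$ is \emph{regular} if
$\limsup\frac1n\log|Df^n_{a,\theta}(x)|<0$ at $\nu\times\Leb$-almost every
point. It is \emph{stochastic} if it has finitely many ergodic invariant
probabilities $\mu_1,\dots,\mu_l\ll\nu\times\Leb$, and almost every
$(\theta,x)$ lies in the basin of some $\mu_i$ and satisfies
\[
\lim_{n\to\infty}\frac1n\log|Df^n_{a,\theta}(x)|=\lambda(\mu_i)>0.
\]
\end{definition}

A stochastic $\vfi_a$ is non-uniformly expanding along the vertical
direction in the sense of \cite{AS}.

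\subsubsection{Regular or stochastic behavior under noise}
When $f_a$ has an absolutely continuous invariant probability, this
measure is unique \cite{BL}. We denote it by $\rho_a$, and its Lyapunov
exponent by $\lambda_a$.

\begin{maintheorem}\label{thm:global}
Assume $(H_1)$ and let $\eta>0$, $K\ge1$, $d\ge0$. There is $\ep>0$ with
the following property. For every forcing of amplitude at most $\ep$
satisfying $(H_2)$, and every $a\in\J$ outside a set of measure less than
$\eta$, one of the following holds.
\begin{enumerate}
\item $f_a$ has an attracting cycle and $\vfi_a$ is regular.
\item $f_a$ has an absolutely continuous invariant probability, $\vfi_a$
is stochastic, and $\|\bar\mu_i-\rho_a\|<\eta$ and
$|\lambda(\mu_i)-\lambda_a|<\eta$ for all $i$.
\end{enumerate}
For independent noise there is a single measure in case (2). It equals
$\nu\times\rho$, where $\rho$ is the unique absolutely continuous
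stationary probability.
\end{maintheorem}

The exceptional set depends on the forcing, but $\ep$ does not. We deduce
Theorem~\ref{thm:global} from a local statement. Call $a_0\in\J$
\emph{admissible} if there are $C,\lambda,\beta>0$ such that $f=f_{a_0}$
satisfies
\begin{equation}\label{eq:adm}
|Df^n(f(0))|\ge C^{-1}e^{\lambda n}
\quad\text{and}\quad
|f^n(0)|\ge C^{-1}n^{-\beta}\qquad\text{for all }n\ge1.
\end{equation}
Misiurewicz parameters are admissible. By \cite{Ly} and
\cite[Theorems A and B]{AM}, so is almost every parameter without an
attracting cycle.

\begin{maintheorem}\label{thm:local}
Assume $(H_1)$, let $a_0$ be admissible, and let $\eta,M>0$, $K\ge1$,
$d\ge0$. There is $\ep_0>0$ with the following property. Let
$0<\ep\le\ep_0$ and take any forcing of amplitude at most $\ep$ satisfying
$(H_2)$. Then for all $a\in[a_0-\ep,a_0+\ep]$ outside a set of measure at
most $\ep|\log\ep|^{-M}$, the map $\vfi_a$ is stochastic and
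\begin{equation}\label{eq:close}
\|\bar\mu_i-\rho_{a_0}\|<\eta,\qquad
|\lambda(\mu_i)-\lambda_{a_0}|<\eta\qquad\text{for all }i.
\end{equation}
For independent noise there is a single measure $\nu\times\rho$, and
$\rho$ is the unique absolutely continuous stationary probability.
\end{maintheorem}

For $\omega=0$ this contains Jakobson's theorem. That case also shows that
an exceptional set is unavoidable, since $a_0$ is a limit of parameters
with attracting cycles.

\subsubsection{The role of the memory bound}
In view of \cite{AS} one may hope to dispense with $(H_2)$. This is
impossible, even for a smooth reparametrization of the standard family.

\begin{maintheorem}\label{thm:counter}
Let $a_0$ be admissible for $t-x^2$. There is a $C^\infty$ diffeomorphism
$A$ of $(-1/4,2)$ fixing $a_0$ such that the family $f_t(x)=A(t)-x^2$ has
the following property. For every small $\ep>0$ there is a forcing of
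amplitude at most $\ep$, which is a function of an irreducible finite
Markov chain, such that for every $a\in[a_0-\ep/2,a_0+\ep/2]$ and every
$x\in I_{a_0}$
\[
\lim_{n\to\infty}\frac1n\log|Df^n_{a,\theta}(x)|=-\infty
\qquad\text{for $\nu$-almost every }\theta .
\]
\end{maintheorem}

These forcings satisfy $(H_2)$ with $d=0$ and with $K$ depending on $\ep$.
So $\ep_0$ in Theorem~\ref{thm:local} must depend on $K$.

\subsection{Strategy of the proof and plan of the text}

In the deterministic theory one discards a parameter as soon as its
critical orbit misbehaves. Here there is one critical orbit for each noise
sequence, and we cannot expect all of them to behave well. We discard a
parameter only when the \emph{probability} of misbehavior exceeds a fixed
small number $q$.

This weak requirement is enough. After a return at distance $e^{-h}$ from
the critical point, an orbit follows a new critical orbit, driven by noise
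that has not been used yet. With probability at least $1-q$ the logarithm
of its derivative gains $h/3$, and otherwise it loses at most $2h$. Let
$e^{-X_n}$ be the scale on which the $n$-th iterate has bounded
distortion. As long as returns are not much deeper than this scale, a high
power of $X_n$, sampled at suitable stopping times, is a supermartingale.
This part of the argument uses only the noise, with the parameter and the
initial point fixed.

Returns much deeper than $e^{-X_n}$ are rare for a different reason. For
each fixed noise sequence, they occur only for a small set of parameters,
or of initial points. Fubini's theorem combines the two estimates, and no
regularity of the noise is needed.

Several tools are borrowed. The binding argument and the use of
subexponential conditions on the critical orbit come from \cite{BC}. The
distortion sum, and the covering of parameter space by intervals of
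bounded distortion, come from \cite{Ts}; see also \cite{Sh,GS}.

Section~\ref{sec:examples} contains examples. Section~\ref{sec:single}
gives the estimates along one orbit, and Section~\ref{sec:mart} the
supermartingales. Parameters are excluded in Section~\ref{sec:param}.
Theorem~\ref{thm:local} is proved in Section~\ref{sec:acim},
Theorem~\ref{thm:global} and Corollary~\ref{cor:two} in
Section~\ref{sec:global}, and Theorem~\ref{thm:counter} in
Section~\ref{sec:counter}.

\section{Examples and open problems}\label{sec:examples}

\begin{example}
Independent noise may have any law on $[-\ep,\ep]$: finitely supported,
singular continuous, or of mixed type. The same noise can be realized over
the two-sided shift. There, absolute continuity of $\mu_i$ says that the
sample measures, obtained by conditioning on the whole past of the noise,
have densities.
\end{example}

\begin{example}
Let $\omega_n$ be a function of the state of a stationary irreducible
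finite Markov chain with stationary vector $(p_i)$. Conditioning on the
state at time $l$ gives $(H_2)$ with $K=1/\min p_i$ and $d=0$. This
includes periodic forcing.
\end{example}

\begin{example}
Let $\alpha$ be the rotation of $\R/\mathbb Z$ by an angle $\xi$ with
$\operatorname{dist}(j\xi,\mathbb Z)\ge cj^{-d}$ for all $j\ge1$, and let
$\omega(\theta)=\ep\operatorname{sign}(\sin2\pi\theta)$. The word
$(\omega_0,\dots,\omega_{n-1})$ is constant on the arcs cut out by the
points $-j\xi$ and $\frac12-j\xi$, $0\le j<n$. These arcs have length at
least $c'n^{-d}$. So every event $F$ as in $(H_2)$ has measure $0$ or at
least $c'n^{-d}$, and $(H_2)$ holds. Here the base has zero entropy.
\end{example}

\subsection{Problems}
\begin{enumerate}
\item Smooth couplings such as $\omega(\theta)=\ep\sin2\pi\theta$, over a
rotation or over an expanding map as in \cite{Vi}, do not satisfy $(H_2)$
and are not covered here. Does Theorem~\ref{thm:local} hold for all
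ergodic forcings in the particular family $t-x^2$? The function $A$ in
Theorem~\ref{thm:counter} is not analytic.
\item For the noise $\pm\ep$ with equal probabilities, can the exceptional
set in Theorem~\ref{thm:local} be taken empty?
\end{enumerate}

\section{Estimates along a single orbit}\label{sec:single}

Until the end of Section~\ref{sec:acim} we are in the setting of
Theorem~\ref{thm:local}. Put $f=f_{a_0}$, $I=I_{a_0}$ and
$W=[a_0-\ep,a_0+\ep]$. Fix a compact interval $U$, with $a_0$ in its
interior, such that $f_t(I)\subset I$ for $t\in U$. For small $\ep$ and
$a\in W$, the maps $f_{a+\omega(\theta)}$ send $I\cup I_a$ into
$I\cap I_a$, so we may work on $I$. The letter $C$ denotes constants that
depend only on the family, $a_0$, $d$ and $M$.

We use the following known facts about $f$.
\begin{enumerate}
\item[(F1)] All cycles of $f$ are repelling, and the preimages of $0$ are
dense in $I$. For each $\delta>0$, derivatives grow uniformly
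exponentially along orbit segments in $I\setminus(-\delta,\delta)$. See
\cite[Chapters II and III]{MS}.
\item[(F2)] $f$ has a unique absolutely continuous invariant probability
$\rho_{a_0}$, and $\lambda_{a_0}>0$. See \cite{NS,BL,Ke}.
\item[(F3)] The following sum is not zero:
\[
\mathcal T=\sum_{m\ge1}
\frac{\partial_tf_t(f^{m-1}(0))|_{t=a_0}}{Df^{m-1}(f(0))}
=\lim_{m\to\infty}\frac{\partial_t(f_t^m(0))|_{t=a_0}}{Df^{m-1}(f(0))}.
\]
\end{enumerate}
For the family $t-x^2$, (F3) is a theorem of Levin \cite{Le}. The general
case follows from the second expression, because the linear conjugacy
multiplies it by $(AB)'/B$.

\subsection{Distortion}
Let $t\in U^{\N}$ and let $x_{j+1}=f_{t_j}(x_j)$ be an orbit in $I$. For
$i\le j$ put
\[
\Lambda_{i,j}=\prod_{l=i}^{j-1}|Df_{t_l}(x_l)|,\qquad
S_{i,j}=\sum_{l=i}^{j-1}\frac{\Lambda_{i,l}}{|x_l|}.
\]
Given a positive value of $R$ at an initial time, we define $R$ and $X$ at
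later times by
\begin{equation}\label{eq:R}
R_j=\frac{R_i+S_{i,j}}{\Lambda_{i,j}},\qquad X_j=\log R_j .
\end{equation}
By the chain rule this holds for every $i$ between the initial time and
$j$. After a visit to $0$ we set $R_j=\infty$. The time $j$ is called
\emph{$u$-deep} if $R_j|x_j|<e^{-u}$.

\begin{lemma}\label{le:dist}
There is $\kappa\in(0,1)$ with the following property. Let $(x_j)$ and
$(y_j)$ be orbits for sequences $t,t'\in U^{\N}$ with $|t_j-t_j'|\le\xi$.
With $\Lambda$ and $S$ referring to $(x_j)$, suppose that
\[
\Delta:=|x_0-y_0|+\xi\sum_{j=1}^n\Lambda_{0,j}^{-1}
\quad\text{satisfies}\quad \Delta\,S_{0,n}\le\kappa .
\]
Then $y_j/x_j\in[\frac12,2]$ for $j<n$, and
$\Lambda_{0,j}(y)/\Lambda_{0,j}(x)\in[\frac12,2]$ for $j\le n$.
\end{lemma}

\begin{proof}
Let $C_0\ge1$ bound $|\partial_tf_t|$ and $|(\log B)'|$, and put
$e_j=|x_j-y_j|/\Lambda_{0,j}$. Since $|f_t(x)-f_t(y)|=B(t)|x+y||x-y|$,
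\[
e_{j+1}\le e_j\Big(1+\frac{e_j\Lambda_{0,j}}{2|x_j|}\Big)
+\frac{C_0\xi}{\Lambda_{0,j+1}} .
\]
By induction $e_j\le C_0\Delta\exp(C_0\Delta S_{0,n})\le2C_0\Delta$ for
$j\le n$, if $\kappa$ is small. Hence
$\sum_{j<n}|y_j/x_j-1|\le2C_0\kappa$. Moreover
\[
\kappa\ge\Delta S_{0,n}\ge\xi\sum_{j<n}
\frac{\Lambda_{0,j}}{|x_j|\Lambda_{0,j+1}}
=\xi\sum_{j<n}\frac1{2B(t_j)x_j^2}\ge\frac{n\xi}{C},
\]
so $\sum_{j<n}|\log B(t'_j)-\log B(t_j)|\le C\kappa$. As
$|Df_t(x)|=2B(t)|x|$, the lemma follows.
\end{proof}

\subsection{Expansion away from the critical point}
The argument for the next lemma goes back to Guckenheimer \cite{Gu}.

\begin{lemma}\label{le:closest}
If $x\in\R$ and $|f^n(x)|\le|f^j(x)|$ for all $0\le j<n$, then
$|Df^n(x)|\ge1$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Suppose first that
$|f^n(x)|=|f^j(x)|$ for some $j<n$. As $f$ is even, $z=f^n(x)$ is fixed by
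$f^{n-j}$, and $|Df^{n-j}(f^j(x))|=|Df^{n-j}(z)|>1$ by (F1). The induction
hypothesis gives $|Df^j(x)|\ge1$, and we are done.

Otherwise $x$ lies in a component $T$ of the open set where all $n$
inequalities are strict. This interval is bounded and $Df^n$ does not
vanish on it. Its endpoints fall under the first case. Since $f^n$ has
negative Schwarzian derivative, the minimum principle gives $|Df^n|\ge1$
on $T$.
\end{proof}

\begin{lemma}\label{le:free}
For each $\delta>0$ there is $L\ge1$ such that the following holds for
small $\ep$. Suppose $|t_j-a_0|\le2\ep$ and $|x_j|\ge\delta$ for
$0\le j<n$. If $n=L$, then $\Lambda_{0,n}\ge8$. If $n<L$ and
$|x_n|<\delta$, then $\Lambda_{0,n}\ge1/2$.
\end{lemma}

\begin{proof}
By (F1), choose $L$ such that $|Df^L|\ge9$ along $f$-orbit segments of
length $L$ outside $(-\delta,\delta)$. As $\ep\to0$, any limit of orbit
segments of length at most $L$ is an $f$-orbit segment. The two claims
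follow by compactness, the second from Lemma~\ref{le:closest}.
\end{proof}

\subsection{Critical orbits and recovery}
For $t\in U^{\N}$, let $(c_m)$ be the orbit with $c_0=0$, and let $D_m$ be
the value of $\Lambda_{1,m}$ for this orbit. Both $c_m$ and $D_m$ are
determined by $t_0,\dots,t_{m-1}$. For the constant sequence $a_0$ we
write $\bar c_m$ and $\bar D_m$. By \eqref{eq:adm} we can fix
$\gamma\in(0,1)$ with $\bar D_m\ge2\gamma e^{\sqrt m}$ and
$|\bar c_m|\ge2\gamma e^{-m^{1/8}}$ for all $m\ge1$. The \emph{failure
time} of $t$ is
\[
\sigma(t)=\min\big\{m\ge1:\ D_m<\gamma e^{\sqrt m}\ \text{ or }\
|c_m|<\gamma e^{-m^{1/8}}\big\}\in\N\cup\{\infty\}.
\]
Since $D_1=1$ and $D_m=2B(t_{m-1})|c_{m-1}|D_{m-1}$ for $m\ge2$,
\begin{equation}\label{eq:summable}
D_m\ge C^{-1}e^{\sqrt m/2}\qquad\text{for }1\le m\le\sigma(t).
\end{equation}

\begin{lemma}\label{le:recover}
There is $\delta\in(0,1/e)$ with the following property. Let $t\in U^{\N}$
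and $0<|x_0|=e^{-h}<\delta$. Let $p$ be the least $m\ge1$ such that
$D_m\ge e^{3h/2}$ or $m=\sigma(t)$. Then $p\le4h^2$, and the orbit of
$x_0$ satisfies
\[
S_{0,m}\le2e^h\quad\text{and}\quad\Lambda_{0,m}\ge10e^{-2h}
\qquad\text{for }1\le m\le p .
\]
If $p<\sigma(t)$, then also $\Lambda_{0,p}\ge10e^{h/3}$.
\end{lemma}

\begin{proof}
For $1\le m<p$ we have $\gamma e^{\sqrt m}\le D_m<e^{3h/2}$. So $p\le4h^2$
for large $h$, and
\[
\sum_{m=1}^{p-1}\frac{D_m}{|c_m|}
\le4h^2e^{3h/2}\gamma^{-1}e^{(4h^2)^{1/8}}\le e^{7h/4}.
\]
Since $|x_1-c_1|=B(t_0)e^{-2h}$, Lemma~\ref{le:dist} applies, with
$\xi=0$, to the orbits of $c_1$ and $x_1$. It gives
$\Lambda_{1,m}\ge D_m/2$ and $S_{1,m}\le4e^{7h/4}$ for $m\le p$. Therefore
\[
S_{0,m}\le e^h+Ce^{3h/4},\qquad \Lambda_{0,m}\ge C^{-1}e^{-h}D_m .
\]
Here $D_m\ge1/C$ by \eqref{eq:summable}, and $D_p\ge e^{3h/2}$ if
$p<\sigma(t)$. The claims follow when $\delta$ is small.
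\end{proof}

We fix this $\delta$, and the corresponding $L$ from Lemma~\ref{le:free}.

\subsection{Steps}
Assume $|t_j-a_0|\le2\ep$ for all $j$. The \emph{step} of an orbit
starting at time $s$ is defined as follows. Let $r$ be the first time in
$[s,s+L)$ with $|x_r|<\delta$, and put $r=s+L$ if there is none.
\begin{itemize}
\item If $r=s+L$, the step has \emph{depth} $h=1$, it ends at $s'=r$, and
it \emph{succeeds}.
\item If $r<s+L$, the step has depth $h=-\log|x_r|$. It ends at $s'=r+p$,
where $p$ is given by Lemma~\ref{le:recover} for the point $x_r$ and the
sequence $(t_r,t_{r+1},\dots)$. It \emph{fails} if
$p=\sigma(t_r,t_{r+1},\dots)$, and succeeds otherwise.
\end{itemize}
Steps of infinite depth will never be carried out.

\begin{lemma}\label{le:step}
There is $C_1\ge1$ such that every step of finite depth satisfies the
following.
\begin{enumerate}
\item $s'-s\le5Lh^2$.
\item For $s\le j\le r$, we have $\log\Lambda_{s,j}\ge-C_1$ and
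$X_j\le\max(X_s,0)+C_1$. This also holds if $h=\infty$.
\item For $r<j\le s'$, we have $\log\Lambda_{s,j}\ge-2h$. If $X_s\ge C_1$,
then also $X_j\le\max(X_s,h)+2h$.
\item If the step succeeds, then $\log\Lambda_{s,s'}\ge h/3$. If in
addition $X_s\ge C_1$, then $X_{s'}\le\max(X_s,h)-h/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because $s'-s\le L+4h^2$. For $s\le j\le r$ we have
$\Lambda_{s,j}\ge1/C$ and $S_{s,j}\le C$, which gives (2). The bounds on
$\Lambda$ in (3) and (4) follow from Lemmas~\ref{le:free}
and~\ref{le:recover}.

Now let $X_s\ge C_1$, with $C_1$ large. If $r=s+L$, then
$R_{s'}\le R_s/8+C\le R_s/4$. If $r<s+L$, then $R_r\le2R_s+C\le3R_s$, and
so $R_j\le5\max(R_s,e^h)/\Lambda_{r,j}$ for $r<j\le s'$. We conclude by
Lemma~\ref{le:recover}.
\end{proof}

We also take $C_1\ge\max_U|\log B|$.

\section{Two supermartingales}\label{sec:mart}

Fix the constants
\[
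\ell=d+M+2,\qquad k=16(\ell+1),\qquad q=10^{-k}.
\]
For $a\in W$ let
$\sigma_a(\theta)=\sigma(a+\omega_0(\theta),a+\omega_1(\theta),\dots)$.
The \emph{exclusion time} of $a$ is
\[
\tau(a)=\min\Big\{n:\ \sum_{m=1}^nKm^d\,\nu\{\sigma_a=m\}>q\Big\}
\in\N\cup\{\infty\}.
\]
We shall keep the parameters with $\tau(a)=\infty$.

In this section $a$ is fixed and $t_j=a+\omega_j$. We consider either the
orbit of a fixed point $x_0\in I$, with a constant initial value $R_0$, or
the critical orbit, with a constant initial value $R_1$. Let $\F_j$ be the
$\sigma$-algebra generated by $\omega_0,\dots,\omega_{j-1}$. Then $x_j$
and $X_j$ are $\F_j$-measurable. If a step starts at a stopping time, then
$r$ and $s'$ are stopping times. Its depth is $\F_r$-measurable and its
outcome is $\F_{s'}$-measurable.

Applying $(H_2)$ for each value of $r$ gives
$\nu(\sigma_a\circ\alpha^r<\tau(a)\mid\F_r)\le q$. A step fails only if
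$\sigma_a\circ\alpha^r=p\le4h^2$. Hence
\begin{equation}\label{eq:q}
\nu(\text{the step fails}\mid\F_r)\le q
\qquad\text{on the event }\{4h^2<\tau(a)\}.
\end{equation}
This is the only place where $(H_2)$ is used.

\begin{lemma}\label{le:climb}
Let $u\ge C_1$, $H\ge Y\ge100u$ and $i<n$. Let $G$ be the event that no
time in $[i,n)$ is $u$-deep.
\begin{enumerate}
\item If $16H^2<\tau(a)$, then
\[
\nu\Big(G,\ \min_{i\le j\le n}X_j\le Y,\ X_n>5H\ \Big|\ \F_i\Big)
\le(n-i)\Big(\frac{3Y}{H}\Big)^k .
\]
\item If $\tau(a)=\infty$ and $n-i\ge2L$, then
\[
\nu\Big(G,\ X_i\le H,\ \min_{i\le j\le n}X_j>Y\ \Big|\ \F_i\Big)
\le\frac{CH^2}{n-i}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a step starting with $Y<X_s<\infty$, and write $X=X_s$. Call it
\emph{legal} if $h\le X+2u$; this is decided at time $r$. On $G$, every
such step with $i\le s$ and $r<n$ is legal. Indeed, either $h=1$, or
$h\le X_r+u\le X+C_1+u$.

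For a legal step, $y=h/X\le1.02$ and $\max(X,h)\le X+h/50$. By
Lemma~\ref{le:step}, we have $X_{s'}\le X(1-y/4)$ if the step succeeds,
and $X_{s'}\le X(1+3y)$ in any case. Also
\begin{equation}\label{eq:inside}
X_j\le5X_s\quad\text{for }s\le j\le r,
\text{ and for }s\le j\le s'\text{ if the step is legal}.
\end{equation}
Let $b\in\{2,k\}$. By convexity, $(1+3y)^b\le1+7^ky/2$ for $0\le y\le2$.
So \eqref{eq:q} shows that a legal step with $4h^2<\tau(a)$ satisfies
\begin{equation}\label{eq:drift}
\E\big[(X_{s'}^+)^b\mid\F_r\big]
\le X^b\Big[(1-q)\Big(1-\frac y4\Big)+q\Big(1+\frac{7^ky}2\Big)\Big]
\le X^b-\frac{X^{b-1}h}8 .
\end{equation}

(1) Fix $j\in[i,n)$ and carry out consecutive steps from time $j+1$. Stop
at the first endpoint, the initial one included, where $X\notin(Y,H)$.
Kill the process at the first illegal step. All steps carried out have
$h\le2H$. By \eqref{eq:drift}, the values of $(X^+)^k$ at the endpoints
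form a supermartingale, if we give the killed process the value $0$. Let
$E_j$ be the event that $X_{j+1}\le3Y$ and the process stops with
$X\ge H$. The maximal inequality gives $\nu(E_j\mid\F_i)\le(3Y/H)^k$.

On the event in (1), let $j<n$ be the last time in $[i,n]$ with
$X_j\le Y$. Since $j$ is not $u$-deep, $|x_j|^{-1}\le e^{Y+u}$, and
\eqref{eq:R} gives $X_{j+1}\le2Y+2u+C_1\le3Y$. The process started at
$j+1$ cannot stop with $X\le Y$ at a time up to $n$, and it cannot be
killed in a step with $r<n$. If it did not stop with $X\ge H$, then
\eqref{eq:inside} would give $X_n\le5H$. So $E_j$ occurs, and (1) follows
by summing over $j$.

(2) On $\{X_i\le H\}$, carry out steps from time $i$. Stop at the first
endpoint where $X\le Y$, and kill the process at the first illegal step.
Summing \eqref{eq:drift} with $b=2$ shows that the sum of $X_sh$ over the
steps carried out has conditional expectation at most $8H^2$. Each of
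these steps lasts at most $5Lh^2\le10LX_sh$. So their total duration has
conditional expectation at most $80LH^2$. On the event in (2) this
duration is at least $n-i-L$, and Markov's inequality applies.
\end{proof}

The second supermartingale shows that slow recurrence of the critical
orbit makes growth of its derivative very likely.

\begin{lemma}\label{le:growth}
There is $n_0$, independent of $\ep$, of $a$ and of the forcing, such that
for $n_0\le n\le\tau(a)$
\[
\nu\{\sigma_a=n,\ D_n<\gamma e^{\sqrt n}\}\le e^{-\sqrt n}.
\]
\end{lemma}

\begin{proof}
Let $H=2n^{1/8}$, so that $4H^2<n$ for large $n$. Carry out steps along
the critical orbit from time $1$, and kill the process at the first step
with $h>H$. Put $g=h/3$ for a successful step and $g=-2h$ for a failed
one. With $y=h/H\le1$, \eqref{eq:q} gives
\[
\E\big[e^{(h/6-g)/H}\mid\F_r\big]\le(1-q)e^{-y/6}+qe^{13y/6}\le1 .
\]
The last inequality holds at $y=0$ and $y=1$, and so in between by
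convexity. Thus the running product $Z$ of the factors $e^{(h/6-g)/H}$ is
a non-negative supermartingale starting at $1$.

On the event in the statement, $|c_j|\ge e^{-H}$ for $1\le j<n$, so no
step with $r<n$ is killed. Let $s$ be the last endpoint with $s\le n$. By
Lemma~\ref{le:step}, $n-s\le5LH^2$ and $\log\Lambda_{s,n}\ge-2H-C_1$.
Summing over the steps before $s$,
\[
\sum h\ge\frac{s-1}{5LH}\ge\frac n{10LH},\qquad
\sum g\le\log D_s\le\sqrt n+2H+C_1 .
\]
So $\log Z\ge n^{3/4}/C\ge\sqrt n$ at time $s$, for large $n$. The maximal
inequality concludes the proof.
\end{proof}

\section{Exclusion of parameters}\label{sec:param}

From now on, critical orbits carry the initial value $R_1=1/\ep$.

\begin{lemma}\label{le:start}
For small $\ep$ there is $N\ge|\log\ep|/C$ such that every sequence with
$|t_j-a_0|\le2\ep$ satisfies $\sigma(t)>N$, and $X_N\le C\log N$ along its
critical orbit.
\end{lemma}

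\begin{proof}
Let $N$ be the least $m$ with $\bar D_m\ge\ep^{-1}|\log\ep|^{-\beta-2}$.
By \eqref{eq:adm} and the boundedness of $Df$, the number $N$ is
comparable to $|\log\ep|$, and
\[
\sum_{m=1}^N\frac{\bar D_m}{|\bar c_m|}\le\frac{C}{\ep|\log\ep|}.
\]
Compare the orbits of $\bar c_1$ and $c_1$ by Lemma~\ref{le:dist}. Here
$\Delta\le C\ep$, because $\sum1/\bar D_m<\infty$. We obtain
$|c_m|\ge|\bar c_m|/2$ and $D_m\ge\bar D_m/2$ for $m\le N$, and
$S_{1,N}\le1/\ep$. Hence $\sigma(t)>N$ and $R_N\le4|\log\ep|^{\beta+2}$.
\end{proof}

\begin{lemma}\label{le:deep}
Let $u\ge0$ and let $\ep$ be small.
\begin{enumerate}
\item Fix a sequence $(\omega_j)$ in $[-\ep,\ep]$ and $n\ge N$. The set of
$a\in W$ such that $\sigma(a+\omega_0,a+\omega_1,\dots)\ge n$ and $n$ is
$u$-deep for the critical orbit has measure at most $Ce^{-u}\ep$.
\item Fix $t\in U^{\N}$, an interval $J\subset I$, $R_0\ge1/|J|$ and
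$n\ge0$. The set of $x_0\in J$ for which $n$ is $u$-deep has measure at
most $Ce^{-u}|J|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call the set $Z$. For $a\in Z$ put
\[
\varrho(a)=\frac{\kappa'}{\ep^{-1}+S_{1,n}(a)}
=\frac{\kappa'}{R_n(a)D_n(a)}\le\ep ,
\]
where $\kappa'$ is a small constant. Let $|a'-a|\le\varrho(a)$. By
\eqref{eq:summable}, Lemma~\ref{le:dist} applies to the orbits of $c_1(a)$
and $c_1(a')$, with $\Delta\le C\varrho(a)$. So $D_m(a')\ge D_m(a)/2$ for
$m\le n$, and $R_n(a')\ge R_n(a)/8$. With $t_j=a'+\omega_j$,
\[
|c_n'(a')|=D_n(a')\,\bigg|\sum_{m=1}^n
\frac{(\partial_tf_t)(c_{m-1})|_{t=t_{m-1}}}
{\prod_{j=1}^{m-1}Df_{t_j}(c_j)}\bigg| .
\]
The $m$-th term is bounded by $Ce^{-\sqrt m/2}$. As $\ep\to0$ it tends,
uniformly in the sequence, to the $m$-th term of $\mathcal T$. Since
$n\ge N\to\infty$, the sum has modulus at least $|\mathcal T|/2$ for small
$\ep$.

By (F3), $c_n$ is therefore monotone on the interval of radius
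$\varrho(a)$ around $a$, with $|c_n'|\ge D_n(a)/C$. Points of $Z$ in this
interval satisfy $|c_n|<8e^{-u}/R_n(a)$, so they have measure at most
$Ce^{-u}\varrho(a)$. By Vitali's lemma, $Z$ is covered by countably many
of these intervals whose middle fifths are disjoint. Their radii add up to
at most $C\ep$, which proves (1).

(2) Discard the finitely many $x_0$ that reach $0$ before time $n$. Argue
in the same way with $\varrho(x_0)=\kappa/(R_0+S_{0,n})\le|J|$, using
$|dx_n/dx_0|=\Lambda_{0,n}$.
\end{proof}

\begin{proposition}\label{pr:exclusion}
For small $\ep$, we have
$\Leb\{a\in W:\tau(a)<\infty\}\le\ep|\log\ep|^{-M}$.
\end{proposition}

\begin{proof}
We claim that for $n>N$
\begin{equation}\label{eq:key}
\int_{\{a\in W:\ \tau(a)\ge n\}}\nu\{\sigma_a=n\}\,da\le C\ep n^{-\ell}.
\end{equation}
Put $u=(\ell+1)\log n$, $H=n^{1/8}/10$ and $Y=n^{1/16}/30$. If $\ep$ is
small, then $N$ is large, and we have $u\ge C_1$, $H\ge Y\ge100u$,
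$16H^2<n$ and $X_N\le Y$. A pair $(a,\theta)$ with $\tau(a)\ge n$ and
$\sigma_a(\theta)=n$ falls into one of three cases.
\begin{itemize}
\item Some time in $[N,n]$ is $u$-deep. Apply Lemma~\ref{le:deep}(1) for
each $\theta$. These pairs have measure at most
$C\ep ne^{-u}=C\ep n^{-\ell}$.
\item $D_n<\gamma e^{\sqrt n}$. For each $a$ this has probability at most
$e^{-\sqrt n}$, by Lemma~\ref{le:growth}.
\item No time in $[N,n]$ is $u$-deep and $|c_n|<\gamma e^{-n^{1/8}}$. Then
$X_n\ge n^{1/8}-u>5H$. For each $a$ this has probability at most
$n^{1-k/16}=n^{-\ell}$, by Lemma~\ref{le:climb}(1) with $i=N$.
\end{itemize}
This proves \eqref{eq:key}. By Lemma~\ref{le:start} there are no failures
up to time $N$. The definition of $\tau$ now gives
\[
q\Leb\{\tau<\infty\}
\le\int_W\sum_{n\le\tau(a)}Kn^d\,\nu\{\sigma_a=n\}\,da
\le CK\ep\sum_{n>N}n^{d-\ell}\le CK\ep N^{-M-1}.
\]
Since $N\ge|\log\ep|/C$, the proposition follows.
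\end{proof}

\section{Invariant measures and their stability}\label{sec:acim}

In this section $a\in W$ satisfies $\tau(a)=\infty$. We write
$\vfi=\vfi_a$ and $P_0=\nu\times\Leb$, and we regard $x_n$ and $X_n$ as
functions of $(\theta,x_0)\in\X\times I$.

\subsection{Most of the mass is at large scale}

\begin{lemma}\label{le:tail}
For every probability $P\ll P_0$, every constant $R_0>0$ and every
$H\ge1$,
\[
\limsup_{n\to\infty}P\{X_n>H\}\le CH^{-4}.
\]
\end{lemma}

\begin{proof}
The function $X_n$ depends on $\theta$ only through the $\omega_j$. By
approximating the density of $P$ in $L^1$, we may assume that $P$ is the
normalized restriction of $P_0$ to $E\times J$, where $E\in\F_l$ for some
$l$ and $J$ is an interval. As $X_n$ increases with $R_0$, we may assume
$R_0\ge1/|J|$. We may also assume that $H$ exceeds a large constant.

Put $T=\lceil H^8\rceil$, $u=12\log H$ and $Y=H^{1/2}$. For $n>l$ let
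$i=\max(l,n-T)$. By Lemma~\ref{le:deep}(2), the probability that some time
in $[i,n)$ is $u$-deep is at most $CTe^{-u}\le CH^{-4}$. Next apply
Lemma~\ref{le:climb}(1) for each $x_0$, with $H/5$ in place of $H$. The
probability that there is no such time, that $X_j\le Y$ for some
$j\in[i,n]$, and that $X_n>H$, is at most $T(15H^{-1/2})^k\le CH^{-4}$.
Consequently
\begin{equation}\label{eq:short}
P\{X_n>H\}\le CH^{-4}+P\{X_l>H^{1/2}\}\qquad\text{if }l\le n<l+T .
\end{equation}
If $n\ge l+T$, we also use Lemma~\ref{le:climb}(2), with $H^2$ in place of
$H$. It contributes $CH^4/T$, and so
\begin{equation}\label{eq:long}
P\{X_n>H\}\le CH^{-4}+P\{X_{n-T}>H^2\}\qquad\text{if }n\ge l+T .
\end{equation}
Iterate \eqref{eq:long} with $H_j=H^{2^j}$ until \eqref{eq:short} applies,
say at $j=j(n)$. This gives
\[
P\{X_n>H\}\le C\sum_{j\ge0}H_j^{-4}+P\{X_l>H_{j(n)}^{1/2}\}.
\]
As $n\to\infty$ we have $j(n)\to\infty$. The last term then tends to zero,
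because $X_l$ is finite almost everywhere.
\end{proof}

Let $\mathcal K_H$ be the set of measures on $I$ whose density, extended
by zero to $\R$, has variation at most $28e^H$. These densities are
bounded by $28e^H$. The set $\mathcal K_H$ is convex, and it is compact in
norm by Helly's theorem.

\begin{lemma}\label{le:bv}
For every probability $P\ll P_0$, every $H\ge1$ and every measurable
$Z\subset\X\times I$,
\begin{align}
\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}P(\vfi^{-j}Z)
&\le CH^{-4}+Ce^HP_0(Z),\label{eq:ac}\\
\limsup_{n\to\infty}\operatorname{dist}\big((x_n)_*P,\mathcal K_H\big)
&\le CH^{-4}.\label{eq:compact}
\end{align}
\end{lemma}

\begin{proof}
By approximation and convexity we may take $P=\nu_E\times\psi\,dx$. Here
$\nu_E$ is the normalized restriction of $\nu$ to a measurable set, and
$\psi$ is a $C^1$ probability density supported in
$\operatorname{int}I$. Put $R_0=\int|\psi'|$. Let $\chi$ be a $C^1$
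function with values in $[0,1]$, equal to $1$ on $(0,e^H]$ and to $0$ on
$[2e^H,\infty]$, with $|\chi'|\le2e^{-H}$.

Fix $\theta$ and $n$, let $w=\psi\,\chi(R_n)$, and let primes denote
derivatives in $x_0$. The function $w$ vanishes near the critical points
of $x_0\mapsto x_n$. The logarithmic derivatives of $\Lambda_{0,j}$ for
$j\le n$, and of $|x_j|$ for $j<n$, are bounded by $S_{0,n}$. So
$|R_n'|\le3S_{0,n}R_n$, and on $\{R_n\le2e^H\}$
\[
\Big|\Big(\frac w{x_n'}\Big)'\Big|
\le\frac{|\psi'|+13\psi S_{0,n}}{\Lambda_{0,n}}
\le\Big(\frac{|\psi'|}{R_0}+13\psi\Big)R_n .
\]
For $g\in C^1(\R)$, integration by parts gives
\[
\Big|\int Dg(x_n)\,w\,dx_0\Big|
=\Big|\int g(x_n)\Big(\frac w{x_n'}\Big)'dx_0\Big|\le28e^H\sup|g| .
\]
Hence the image of $w\,dx_0$ under $x_n$ belongs to $\mathcal K_H$, and so
does its average over $\theta$. The rest of $P$ has mass at most
$P\{X_n>H\}$, so Lemma~\ref{le:tail} gives \eqref{eq:compact}. Writing
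$Z_\theta$ for the sections of $Z$, we also get
\[
P(\vfi^{-n}Z)\le P\{X_n>H\}
+28e^H\int\Leb(Z_{\alpha^n(\theta)})\,d\nu_E(\theta).
\]
Now \eqref{eq:ac} follows from Lemma~\ref{le:tail} and the ergodic theorem
for $\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
We may assume $\eta<\min(1,\lambda_{a_0})$. By
Proposition~\ref{pr:exclusion}, it suffices to treat parameters with
$\tau(a)=\infty$.

\subsubsection*{Existence and finiteness}
Let $Z=\vfi^{-1}Z$ have positive $P_0$-measure, and let $P$ be the
normalized restriction of $P_0$ to $Z$. Then \eqref{eq:ac}, with $H$ a
large constant, gives $P_0(Z)\ge1/C$. So, modulo null sets, the invariant
sets form a finite algebra. Let $Z_1,\dots,Z_l$ be its atoms.

Fix a non-principal ultrafilter on $\N$. For $P\ll P_0$, let $\mu_P(Z)$ be
the limit along it of the averages in \eqref{eq:ac}. This set function is
finitely additive and invariant. By \eqref{eq:ac} it tends to zero with
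$P_0(Z)$, so it is a countably additive probability and $\mu_P\ll P_0$.

Let $\mu_i$ be obtained in this way from the normalized restriction of
$P_0$ to $Z_i$. It is carried by the atom $Z_i$, and is therefore ergodic.
Distinct ergodic measures are separated by an invariant set, so $Z_i$
carries no other absolutely continuous invariant probability. Applying
\eqref{eq:ac} to $P=\mu_i$ gives
\begin{equation}\label{eq:log}
\bar\mu_i\{|x|<e^{-2H}\}\le CH^{-4}\qquad\text{for all }H\ge1.
\end{equation}
In particular the logarithm of the derivative is $\mu_i$-integrable.

For a finite $\mu_i$-integrable function, the set where the Birkhoff
averages converge to the integral is invariant and has full
$\mu_i$-measure. So it contains $P_0$-almost all of $Z_i$. It follows that
almost every point of $Z_i$ is in the basin of $\mu_i$ and has exponent
$\lambda(\mu_i)$.

\subsubsection*{Stability and positivity}
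Suppose that \eqref{eq:close} fails for measures $\mu^{(n)}$ belonging to
a sequence of forcings, and of parameters with $\tau=\infty$, where
$\ep_n\to0$. By \eqref{eq:compact} with $P=\mu^{(n)}$, all the projections
$\bar\mu^{(n)}$ lie within $CH^{-4}$ of $\mathcal K_H$, for every $H$. So
a subsequence converges in norm to an absolutely continuous probability
$\rho$. For Lipschitz $g$, invariance gives
\[
\Big|\int(g\circ f-g)\,d\bar\mu^{(n)}\Big|
\le C\ep_n\operatorname{Lip}(g).
\]
Thus $\rho$ is $f$-invariant, and $\rho=\rho_{a_0}$ by (F2). By
\eqref{eq:log}, the function $\log|x|$ is uniformly integrable with
respect to the measures $\bar\mu^{(n)}$. So
$\lambda(\mu^{(n)})\to\lambda_{a_0}$ along the subsequence, a
contradiction. This proves \eqref{eq:close}. In particular
$\lambda(\mu_i)>0$, and $\vfi_a$ is stochastic.

\subsubsection*{Independent noise}
Let $P$ be $P_0$ normalized. Each $\vfi^j_*P$ is a product with first
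factor $\nu$, so $\mu_P=\nu\times\rho$ for some $\rho$. Also
$\mu_P=\sum_iP(Z_i)\mu_i$.

We now use the classical argument of the random ergodic theorem. Let $g$
be the indicator of $Z_i$ and let $\bar g(x)=\int g(\theta,x)\,d\nu$.
Under $\mu_P$, the conditional expectation of $g$ given
$x_0,\omega_0,\dots,\omega_{n-1}$ is $\bar g(x_n)$. This martingale
converges to $g$, and its $L^2$ norm is constant by invariance. So
$g=\bar g(x_0)$ almost everywhere.

Hence $\mu_i=\nu\times\bar\mu_i$, and the $\bar\mu_i$ are mutually
singular. By \eqref{eq:close} they are at distance less than $2$ from each
other, so $l=1$. Finally, if $\rho'$ is an absolutely continuous
stationary probability, then $\nu\times\rho'$ is invariant and therefore
equals $\mu_1$. \qed

\section{The global statement}\label{sec:global}

We need the following standard persistence property.

\begin{lemma}\label{le:regular}
Suppose that $f_{a_0}$ has a hyperbolic attracting cycle. For small $\ep$
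and every sequence with $|t_j-a_0|\le2\ep$, Lebesgue almost every
$x_0\in I_{a_0}$ satisfies $\limsup\frac1n\log\Lambda_{0,n}<0$.
\end{lemma}

\begin{proof}
The basin of the cycle contains $0$ and is open and dense. Its complement
$\Gamma$ in $I_{a_0}$ is a compact uniformly expanding set \cite{MS}.
Choose a small trapping neighborhood $V$ of the cycle. For small $\ep$,
perturbed orbits that enter $V$ stay there and have negative upper
exponent. Any given compact subset of the basin is carried into $V$ once
$\ep$ is small.

Let $x_0$ be an interior point whose orbit never enters $V$. This orbit
stays near $\Gamma$, so it is uniformly expanded. With $R_0=1$, we get
$\Lambda_{0,n}\to\infty$ and $R_n\le C$. Lemma~\ref{le:dist}, which does
not use admissibility, now shows that arbitrarily small intervals around
$x_0$ are mapped with bounded distortion onto intervals of length at least
$1/C$. A definite proportion of any such interval lies in a fixed compact
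subset of the basin. So $x_0$ is not a density point of the set of points
that never enter $V$. That set is therefore null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $\J_n$ be the set of $a_0$ for which one of the following holds.
\begin{itemize}
\item $a_0$ is admissible, and Theorem~\ref{thm:local} holds with $\eta/2$
in place of $\eta$, with $M=1$ and with $\ep_0=1/n$.
\item For every $\ep\le1/n$, every $a\in[a_0-\ep,a_0+\ep]$ and every
forcing of amplitude at most $\ep$, the map $f_a$ has an attracting cycle
and $\vfi_a$ is regular.
\end{itemize}
By \cite{Ly,AM}, Theorem~\ref{thm:local} and Lemma~\ref{le:regular}, the
sets $\J_n$ increase to a set of full measure. Choose $n$ such that $\J_n$
has outer measure greater than $|\J|-\eta/2$, and let $\ep\le1/n$. Cover
$\J_n$ by at most $1+|\J|/\ep$ closed intervals of radius $\ep$ centered
in $\J_n$.

From each interval with admissible center, remove two exceptional sets of
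Theorem~\ref{thm:local}: that of the given forcing and that of the zero
forcing. Their total measure is at most $2(|\J|+\ep)/|\log\ep|$, which is
less than $\eta/2$ for small $\ep$. The remaining parameters in these
intervals satisfy (2), by the triangle inequality. The parameters in the
other intervals satisfy (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Let $a_0$ be admissible for the logistic family and write
$(s,t)=(a+e,a-e)$. For each $|e|\le\ep$, apply Theorem~\ref{thm:local} to
the noise taking the values $e$ and $-e$ with probabilities $p$ and $1-p$.
The condition $\tau=\infty$ is a Borel condition on $(a,e)$. By Fubini's
theorem, the proportion of the square $\{|a-a_0|\le\ep,\ |e|\le\ep\}$ on
which it holds tends to $1$ as $\ep\to0$. Finally, the common fixed point
$0$ is repelling, and every random orbit in $(0,1)$ enters the trapping
interval $\frac12+I_{a_0}$. So the conclusions hold on $[0,1]$.
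\end{proof}

\section{Forcings with long memory}\label{sec:counter}

We prove Theorem~\ref{thm:counter}. Raising the order of a tangency and
then flattening it is an idea from homoclinic bifurcation theory
\cite{GTS}. The effect of long runs of a superattracting map is the
critical intermittency of \cite{AGH,HK}.

Let $Q_t(x)=t-x^2$, $f=Q_{a_0}$ and $I=I_{a_0}$. For a word
$w=(t_0,\dots,t_{m-1})$ put $Q_w=Q_{t_{m-1}}\circ\dots\circ Q_{t_0}$, and
let $D(w)$ be the derivative of $Q_{t_{m-1}}\circ\dots\circ Q_{t_1}$ at
the point $t_0=Q_{t_0}(0)$. The word $w+s$ is obtained by adding $s$ to
every letter.

\begin{lemma}\label{le:flat}
For every $\zeta\in(0,1)$ there are a finite set
$T\subset(a_0-\zeta,a_0+\zeta)\setminus\{a_0\}$ and a letter $t_*\in T$
with the following property. For each $i\ge1$ there is a word $w$ over
$T$, in which $t_*$ occurs exactly once and as the last letter, such that
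$Q_{w+s}(0)=O(s^i)$ as $s\to0$.
\end{lemma}

\begin{proof}
Let $z$ be an accumulation point of the sequence $\bar c_n=f^n(0)$. By
(F1) there are $y$ and $l\ge1$ with $|y-z|<\zeta/4$ and $f^l(y)=0$. Since
$0$ is not periodic, $Df^l(y)\ne0$. Take a large $n$ with
$|\bar c_n-z|<\zeta/4$. Let $w$ have length $m=n+l$, with all letters
equal to $a_0$ except $t_{n-1}=a_0+y-\bar c_n$. Then $Q_w(0)=0$, and
$|D(w)|=\bar D_n|Df^l(y)|$ is so large that $b=1/(2D(w))$ satisfies
$|b|<\zeta/2$.

Perturb $t_0,\dots,t_{m-2}$ slightly, and adjust $t_*=t_{m-1}$ so that
$Q_w(0)=0$ still holds. We keep the notation $b=1/(2D(w))$. The letter
$t_*$ is a polynomial in the others, of degree two in $t_{m-2}$. So for a
generic small perturbation $t_*\ne a_0$, and none of the numbers
\[
t_0,\dots,t_{m-2},\quad t_0+b^2,\quad t_*+b,\quad t_*-b
\]
equals $a_0$ or $t_*$. Let $T$ consist of these numbers and $t_*$. The
word $w$ settles the case $i=1$.

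Suppose that $w=(t_0,v,t_*)$ works for $i$, and that $b'=1/(2D(w))$ equals
$\pm b$. Put
\[
w'=(t_0,\ v,\ t_*+b',\ t_0+b^2,\ v,\ t_*),\qquad
c(s)=Q_{w+s}(0)=O(s^i).
\]
Along $w'+s$, the first half of the word sends $0$ to $b'+c(s)$. The next
letter sends this point to $t_0+s-2b'c(s)-c(s)^2$. The remaining letters
send $t_0+s+\xi$ to $c(s)+D(w)\xi+O(|s\xi|+\xi^2)$. Therefore
\[
Q_{w'+s}(0)=\big(1-2b'D(w)\big)c(s)+O(s^{i+1})=O(s^{i+1}).
\]
Moreover $D(w')=-2b'D(w)^2=-D(w)$, so the induction continues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
\emph{The family.} Apply Lemma~\ref{le:flat} with small $\zeta_i\to0$,
decreasing so fast that the resulting sets $T_i$ are disjoint. Let $t_*^i$
be the distinguished letter of $T_i$, and let $w_i$ be a word as in the
lemma with $Q_{w_i+s}(0)=O(s^{i+1})$. Let $\chi$ be a smooth function
equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
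\[
A(t)=t+\sum_{i\ge1}A_i(t),\qquad
A_i(t_*^i+s)=-Q_{w_i+s}(0)\,\chi(s/\varrho_i).
\]
We have $\|A_i\|_{C^i}\to0$ as $\varrho_i\to0$. Choose $\varrho_i$ so that
$\|A_i\|_{C^i}\le4^{-i}$, and so that $6\varrho_i$ is less than the
distance from $t_*^i$ to the other points of
$\{-1/4,a_0,2\}\cup\bigcup_jT_j$. Then $A$ is a $C^\infty$ diffeomorphism
of $(-1/4,2)$ fixing $a_0$. It is the identity near every letter of $w_i$
except the last.

Given a small $\ep$, fix $i$ with $\zeta_i\le\ep/2$. Let $F_s$ be the
composition of the maps $f_t(x)=A(t)-x^2$ along $w_i+s$. By construction
there is $\varrho>0$ such that $F_s(0)=0$ for all $|s|\le\varrho$. Since
$F_s$ is even, there is $C_*$ such that $|F_s(x)|\le C_*x^2$ and
$|DF_s(x)|\le C_*|x|$ on $I$. Let $V=\{x\in I:C_*|x|<1/e\}$. For $x\in V$
we get $C_*|F_s^j(x)|\le e^{-2^j}$, and so
\begin{equation}\label{eq:super}
|DF_s^n(x)|\le e^{-2^{n-1}}
\qquad\text{for }x\in V,\ |s|\le\varrho,\ n\ge1.
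\end{equation}

\emph{The forcing.} Let $W'=[a_0-\ep/2,a_0+\ep/2]$. We use two finite
collections of words with letters in $[-\ep,\ep]$. The \emph{trapping
words} are the words $w_i-a'$, where $a'$ runs over a finite
$\varrho$-dense subset of $W'$. At each parameter $a\in W'$, one of them
acts as $F_s$ for some $|s|\le\varrho$.

Given $(a,x)\in W'\times I$, by (F1) there is $t\in W'$ such that $f_t(x)$
is an iterated preimage of $0$ under $f$. At the parameter $a$, a word
$(t-a,a_0-a,\dots,a_0-a)$ then sends $x$ to $0$. By compactness there are
finitely many \emph{steering words} such that, for each $(a,x)$, one of
them sends $x$ into $V$.

Concatenate these words at random as follows. With probability $3/4$ the
current word is repeated; otherwise the next word is drawn uniformly from
all of them. The pair formed by the current word and the position in it is
an irreducible finite Markov chain. We take its stationary version and let
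$\omega_n$ be the current letter.

\emph{The exponent.} Fix $a\in W'$ and $x\in I$. For large $j$ let
$n=\lceil2\log_2j\rceil+1$. Condition on the past at the end of any word.
With probability at least $c(3/4)^n\ge c'j^{-5/6}$, the next word steers
the orbit into $V$ and is followed by $n$ copies of a trapping word for
$a$. By \eqref{eq:super}, the derivative along these $n$ copies is at most
$e^{-j^2}$.

The first $j$ words contain at least $j/(n+1)-2$ disjoint trials of this
kind. The probability that none of them succeeds is at most
$\exp(-c''j^{1/6}/\log j)$, which is summable in $j$. So almost surely,
for all large $j$, the first $j$ words contain a stretch with derivative
at most $e^{-j^2}$. The words have bounded length and the derivatives of
the maps are bounded above. Hence the exponent is $-\infty$.
\end{proof}

\end{document}
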